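\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newenvironment{pf}{\noindent{\it Proof.}}{\hfill$\Box$\medskip}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\ep}{\epsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\title{\textbf{Closed stationary solutions to the vacuum Einstein field equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct closed 4-dimensional spacetimes which have a timelike Killing field and satisfy $Ric(g_M)=-g_M$. More precisely, a principal circle bundle over a closed oriented fibred hyperbolic 3-manifold carries a stationary Einstein metric if and only if its Euler class is not torsion, and it then carries infinitely many. Hence every closed hyperbolic 3-manifold is finitely covered by the orbit space of a geodesically complete stationary vacuum spacetime.
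\end{abstract}

\section{Introduction}

A spacetime $(M,g_M)$ is a connected manifold with a metric of signature $(-,+,\dots,+)$. We call it stationary if it has a Killing field $X$ that is timelike everywhere. The vacuum Einstein equation with cosmological constant is
\begin{equation}\label{EE}
Ric(g_M)=\lambda g_M .
\end{equation}

An old problem in general relativity asks whether a gravitational field can remain in equilibrium with no matter, horizon or singularity to support it. In dimension 4 with $\lambda=0$, Einstein--Pauli \cite{EP} and Lichnerowicz \cite{L} gave negative answers under asymptotic conditions, which Anderson \cite{A} removed. B.-L. Chen \cite{C} then removed the chronology condition. His theorem says that a geodesically complete stationary solution of (\ref{EE}) in dimension 4 with $\lambda\ge0$ is flat.

For $\lambda<0$ there is anti-de Sitter space, and there are the large families of \cite{ACD,CD}. These solutions are noncompact and are produced by data at conformal infinity, which play the role of a source. To exclude such sources one asks whether $M$ can be closed. A closed stationary spacetime is geodesically complete \cite{K}, because the conserved quantities $g_M(\dot c,\dot c)$ and $g_M(\dot c,X)$ keep the velocity of a geodesic $c$ in a compact set.

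Closed stationary solutions with $\lambda<0$ are classical in dimension 3, where one takes quotients of anti-de Sitter space \cite{KR}. Products with closed hyperbolic manifolds give examples in all dimensions $\ge5$. In dimension 4 the evidence has pointed the other way. The Gauss--Bonnet--Chern formula excludes nonzero constant curvature, and Romero and S\'anchez \cite{RS2} extended this obstruction to a sign condition on the sectional curvatures of the planes containing $X$. The maximum principle excludes static solutions, and Bochner's theorem excludes the Riemannian analogue. To our knowledge, no non-flat closed stationary solution in dimension 4 was known.

Our main result shows that there are many.

\begin{thm}\label{t1}
Let $N$ be a closed oriented hyperbolic 3-manifold which fibres over the circle, and let $M\to N$ be a principal circle bundle. Then $M$ carries a stationary solution of (\ref{EE}) if and only if the Euler class of the bundle is not torsion.

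In that case $M$ carries infinitely many pairwise non-isometric Lorentzian metrics with $Ric(g_M)=-g_M$ for which the circle acts by isometries with timelike orbits. All of them are geodesically complete.
\end{thm}

By Agol's theorem \cite{Ag}, every closed hyperbolic 3-manifold has a finite cover that fibres over the circle. So the fibring hypothesis disappears if we allow finite covers.

\begin{cor}\label{c1}
Let $N$ be any closed hyperbolic 3-manifold. Then a finite cover of $N$ is the orbit space of a closed stationary spacetime with $Ric(g_M)=-g_M$. A principal circle bundle over $N$ has a finite cover carrying a stationary solution of (\ref{EE}) if and only if its Euler class is not torsion.
\end{cor}

Thus the hypothesis $\lambda\ge0$ in Chen's theorem is needed even when there is no infinity. The manifolds $M$ above have Euler characteristic zero and admit no flat Riemannian metric, so they admit no Riemannian Einstein metric at all \cite{B}. Like every closed spacetime, our examples contain closed timelike curves.

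The existence part of Theorem \ref{t1} is derived from the following statement.

\begin{thm}\label{t2}
Let $\Psi$ be an orientation preserving pseudo-Anosov diffeomorphism of a closed oriented surface $\Sigma$ of genus $\ge2$, and let $N$ be its mapping torus. Let $M\to N$ be a principal circle bundle with nonzero Euler number over $\Sigma$. Then for every large integer $k$ there is a smooth circle invariant Lorentzian metric $g_k$ on $M$, with timelike orbits, such that $Ric(g_k)=-g_k$. Moreover $k^{-1}\mathrm{Vol}(M,g_k)$ tends to a positive limit.
\end{thm}

The metric $g_k$ is close to a circular chain of $k$ copies of one explicit solution, which we call the cell. The cell is the region between two degenerate horizons in a Taub--NUT--AdS metric over $\Sigma$ (see \cite{CEJM,MS} for this family). Its ends are asymptotic to $AdS_2\times\Sigma$, so consecutive cells can be joined through long necks. Such a chain is not in equilibrium if all cells have the same hyperbolic structure on $\Sigma$. We therefore let this structure move a Weil--Petersson distance $d_j$ across the $j$-th neck. If $\ep_j$ is the length of $X$ in the middle of that neck, the action is, to leading order and up to constants,
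\[
\sum_j\Big(3\ep_j^2-\frac{\ep_jd_j^2}{4\pi}\Big).
\]
This is critical when $\ep_j=d_j^2/24\pi$ and the hyperbolic structures are equally spaced along a geodesic. The chain can close up because a pseudo-Anosov map has a Weil--Petersson axis.

Several ideas in the proof come from earlier work. The variational Lyapunov--Schmidt reduction is a standard descendant of \cite{FW}. Chains of nearly identical pieces along a geodesic occur for constant mean curvature surfaces in \cite{BM}, long necks for Einstein metrics in \cite{A2}, and slowly varying hyperbolic fibres in \cite{F}. Extremal horizons are joined through a nearly $AdS_2$ region in \cite{MMP}. There the region is held open by negative Casimir energy, whereas here the required energy is positive and is supplied by the vacuum field itself. The decoupling used in Section 3 is a stationary form of Teukolsky's \cite{Te}.

Section 2 contains the field equations, the action, and the necessity of the condition on the Euler class. In Section 3 we find the kernels of the linearized equations on the cell and on the neck. Section 4 constructs the chains, and Section 5 proves the uniform linear estimate. The theorems are proved in Section 6.

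\section{Stationary spacetimes and the reduced action}

\subsection{The field equations}

Let $X$ be a timelike Killing field in dimension 4. Put $u^2=-g_M(X,X)$ and $\vartheta=-u^{-2}g_M(X,\cdot)$, so that
\[
g_M=-u^2\vartheta^2+g .
\]
The quantities $u>0$, $g$ and $\Omega=d\vartheta$ descend to the local orbit space. Let $\omega=u^3*_g\Omega$, and normalize the norm of 2-forms by $|e^1\wedge e^2|=1$. By \cite[\S5.1]{C}, equation (\ref{EE}) is equivalent to
\begin{equation}\label{red}
\begin{split}
&\Delta_g u=-\lambda u-\tfrac12u^3|\Omega|^2,\qquad d\omega=0,\\
&Ric_g-u^{-1}\nabla^2u=\lambda g-\tfrac12u^{-4}\big(|\omega|^2g-\omega\otimes\omega\big).
\end{split}
\end{equation}

Let $M\to N$ be a principal circle bundle with real Euler class $\mathsf e$, and let $T\ne0$. Every closed form $\Omega$ in the class $T\mathsf e$ equals $d\vartheta$ for a nonzero constant multiple $\vartheta$ of a connection form. So a solution of (\ref{red}) on $N$ with $[\Omega]=T\mathsf e$ gives a stationary solution on $M$, of volume $|T|\int_Nu\,dvol_g$.

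The first step of the next proof goes back to \cite{RS1}.

\begin{prop}\label{nec}
Let $M$ be a finite cover of a principal circle bundle with torsion Euler class over a closed hyperbolic 3-manifold. Then $M$ carries no stationary solution of (\ref{EE}).
\end{prop}

\begin{pf}
Suppose it does, and consider the Riemannian metric $\hat g=u^2\vartheta^2+g$. By (\ref{red}),
\[
\Delta_{\hat g}\log u=u^{-1}\Delta_gu=-\lambda-\tfrac12u^2|\Omega|^2 .
\]
If $\lambda\ge0$, integration gives $\lambda=0$ and $\Omega=0$, and $u$ is constant. Then $g$ and $\hat g$ are flat. This contradicts Bieberbach's theorem, since $\pi_1(M)$ is not virtually abelian. Hence $\lambda<0$.

The tensor $\nabla X$ is skew and $\nabla^a\nabla_aX=-\lambda X$. Integration by parts gives $\int_M\alpha(X)\,dvol=0$ for every closed 1-form $\alpha$.

The closure of the flow of $X$ is a torus of isometries of $\hat g$. For an effective torus action on a closed aspherical manifold, the orbit map is injective on $\pi_1$ and has central image \cite{CR}. The centre of $\pi_1(M)$ is generated by a multiple of the fibre. So $X$ generates a circle action whose orbits are homotopic to a nonzero multiple of the fibre. As the Euler class is torsion, there is a closed connection form $\alpha$. Its average along every orbit of $X$ is the same nonzero number, so $\int_M\alpha(X)\,dvol\ne0$. This is a contradiction.
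\end{pf}

From now on $\lambda=-1$. Where $\omega=d\psi$, put $y=u^2$, $\cE=y+i\psi$ and $\tilde g=yg$. Then (\ref{red}) takes the Ernst form (cf. \cite[\S5.1]{C})
\begin{equation}\label{ernst}
Ric_{\tilde g}=\frac{\re(d\cE\otimes d\bar\cE)}{2y^2}-\frac2y\,\tilde g,\qquad
\Delta_{\tilde g}\cE=\frac{\tilde g(d\cE,d\cE)}{y}+2,
\end{equation}
where $\tilde g$ is extended complex bilinearly.

\subsection{The action and its Hessian}

We encode $(g,u)$ in the auxiliary Riemannian metric $G=g+u^2d\tau^2$ on $N\times\mathbb R/\mathbb Z$. All tensors on this product are assumed invariant under $\tau\mapsto\pm\tau+const$. In particular vector fields are tangent to $N$. Unless stated otherwise, $\nabla$, $\langle\ ,\ \rangle$, $\|\cdot\|$ and $H^i$ denote the connection, $L^2$ product, $L^2$ norm and Sobolev spaces of $G$. The measure is $u\,dvol_g$.

For $U=(G,\Omega)$ set
\[
\cS(U)=\int\Big(R_G+2+\tfrac12u^2|\Omega|^2\Big)\,dvol_G .
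\]
On closed $N$, a \emph{variation} is a pair $v=(h,b)$ consisting of a symmetric 2-tensor $h$ and an exact 2-form $b$ on $N$. The equations (\ref{red}) say that $\cS'(U)v=0$ for all variations. We use the norms
\[
\|v\|_i=\|h\|_{H^{i+1}}+\|ub\|_{H^i}.
\]
A pair $\Theta=(\Theta_1,\Theta_2)$ defines the functional $\Theta(v)=\langle\Theta_1,h\rangle+\langle\Theta_2,ub\rangle$, and we put $\|\Theta\|_*=\|\Theta_1\|_{H^1}+\|\Theta_2\|_{H^2}$.

Let $\bar h=h-\frac12(\operatorname{tr}_Gh)G$ and $\beta h=-\dv\bar h$. For a vector field $\xi$,
\begin{equation}\label{ghost}
\beta(L_\xi G)=\nabla^*\nabla\xi-Ric_G\,\xi .
\end{equation}
On $TN$ we have $Ric_G=Ric_g-u^{-1}\nabla^2u$. By (\ref{red}), a solution therefore satisfies
\begin{equation}\label{ricneg}
Ric_G(\xi,\xi)\le-|\xi|^2 .
\end{equation}

Given any background $U$, define the gauge fixed action
\[
\cS_U(v)=\cS(U+v)-\tfrac12\|\beta h\|^2,
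\]
and let $\cH$ be its Hessian at $v=0$. The first variation of $\int(R_G+2)$ is $-\langle Ric_G+G,\bar h\rangle$. The linearized Ricci tensor is $\frac12\Delta_Lh-\frac12L_{\beta h}G$, where $\Delta_L$ is the Lichnerowicz Laplacian \cite{B}. Hence
\begin{equation}\label{hess}
\cH(v,v')=-\tfrac12\cP(h,\bar h')+\langle ub,ub'\rangle+\int\mathcal R(v,v'),
\end{equation}
where $\cP(h,h')=\langle\nabla h,\nabla h'\rangle-2\langle\mathring Rh,h'\rangle$. Here $(\mathring Rh)_{ab}=R_{acbd}h^{cd}$, with the sign for which $\mathring RG=Ric_G$. The term $\mathcal R$ contains no derivatives, and
\begin{equation}\label{rem}
|\mathcal R(v,v')|\le C\big(|Ric_G+G|+|u\Omega|^2\big)|h||h'|+C|u\Omega|\big(|h||ub'|+|h'||ub|\big).
\end{equation}
On noncompact $N$ we define $\cH$ by the same formula. A \emph{test variation} is a pair $(h',da)$ with $h'$ and $a$ smooth and compactly supported.

Suppose $db=0$ and $\cH(v,\cdot)=\Theta$ on test variations. Then
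\[
-\tfrac12\nabla^*\nabla\bar h=\Theta_1+O(h,ub),\qquad db=0,\qquad d\big(u^2*(ub+O(h)-\Theta_2)\big)=0,
\]
where $O(\cdot)$ stands for linear terms of order zero. Assume that $g$ has bounded geometry and that $d\log u$ and $u\Omega$ are bounded with all derivatives. Then $u$ is comparable to a constant on each unit ball. We apply the interior estimates for $\nabla^*\nabla$ and $d+d^*$ alternately and sum over a covering. This gives
\begin{equation}\label{ell}
\|v\|_2\le C\big(\|v\|_0+\|\Theta\|_*\big).
\end{equation}
If $\Theta=0$ and $\|v\|_0<\infty$, the same argument shows that every $\|v\|_i$ is finite.

\subsection{Warped products}

Let $\gamma$ be a metric of curvature $-1$ on $\Sigma$, with area form $dA$ and area $|\Sigma|$. Fix $q=\sqrt3/2$ and consider
\[
g=ds^2+\rho(s)\gamma,\qquad u=u(s),\qquad \Omega=q\,dA .
\]
The form $\omega=qu^3\rho^{-1}ds$ is closed. Put $m=1-\rho$ and $w=(u,m)$. Up to a total derivative, the integrand of $\cS$ is $\cL\,ds\,dA$, where
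\begin{equation}\label{lag}
\cL=\cL_2+\cL_3,\qquad \cL_2=-2(u'm'+um),\qquad \cL_3=\frac{u(m'^2+q^2u^2)}{2(1-m)} .
\end{equation}
Define
\[
\mathsf L_1=\cL_u-(\cL_{u'})',\qquad \mathsf L_2=\cL_m-(\cL_{m'})',\qquad \mathsf L_3=\cL-u'\cL_{u'}-m'\cL_{m'} .
\]
The gradient of $\cS$ with respect to $G$ is diagonal. Its eigenvalues in the $\tau$, $\Sigma$ and $s$ directions are
\begin{equation}\label{eig}
\frac{\mathsf L_1}{2\rho},\qquad -\frac{\mathsf L_2}{2u},\qquad \frac{\mathsf L_3}{2u\rho}.
\end{equation}
Let $dx=u\,ds$ and $Q=u^2\rho$, so that $\tilde g=dx^2+Q\gamma$. The three equations $\mathsf L_i=0$ are equivalent to
\begin{equation}\label{ode}
\begin{split}
&2\rho\rho_{xx}-\rho_x^2=q^2,\qquad Q_{xx}=4\rho-2,\\
&2\rho\rho_xQ_x-(\rho_x^2+q^2)Q=4\rho^2(\rho-1).
\end{split}
\end{equation}

\section{The cell and the neck}

\subsection{The cell}

The \emph{cell} is the solution of (\ref{ode}) given on $-1<x<1$ by
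\[
\rho_*=\frac{1+3x^2}4,\qquad Q_*=\frac{(1-x^2)^2}4,\qquad u_*=\frac{1-x^2}{\sqrt{1+3x^2}} .
\]
We take $s=0$ at $x=0$. Then $s$ ranges over $\mathbb R$ and $G$ is complete. There is a constant $A>0$ such that
\begin{equation}\label{asy}
w_*(s)=A\big(1,\tfrac32\big)e^{-|s|}+O(e^{-2|s|})\qquad\text{as }|s|\to\infty,
\end{equation}
and this expansion may be differentiated. Also $\int u_*\rho_*\,ds=\int\rho_*\,dx=1$. We drop the stars in this subsection.

A tensor $\kappa$ on $(\Sigma,\gamma)$ is TT if it is symmetric, trace free and divergence free. Varying $\gamma$ in such a direction preserves $dA$ to first order and gives cells with the same $\omega$. Moreover $\beta(\rho\kappa)=0$. Hence
\begin{equation}\label{kap}
\cH\big((\rho\kappa,0),v\big)=0\qquad\text{whenever }\|v\|_0<\infty .
\end{equation}
The main point of this section is that there are no other deformations.

\begin{prop}\label{cell}
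On the cell, let $v=(h,b)$ satisfy $\|v\|_0<\infty$, where $b$ is closed and has zero integral over $\Sigma$. If $\cH(v,v')=0$ for all test variations $v'$, then $v=(\rho\kappa,0)$ for a TT tensor $\kappa$.
\end{prop}

\begin{pf}
By Section 2.2, $v$ is smooth and all $\|v\|_i$ are finite.

\emph{Step 1: the gauge term vanishes.} By (\ref{ghost}), (\ref{ricneg}) and integration by parts with cutoffs,
\begin{equation}\label{liou}
\xi\in L^2,\quad \beta(L_\xi G)=0\quad\Longrightarrow\quad \xi=0 .
\end{equation}
Diffeomorphism invariance gives $\cS''(v,L_\xi U)=0$ for compactly supported $\xi$. Hence $\langle\beta h,\beta L_\xi G\rangle=0$ for all such $\xi$. The operator (\ref{ghost}) is symmetric, so (\ref{liou}) gives $\beta h=0$. Thus $v$ solves the linearization of (\ref{red}). By (\ref{liou}) again, it suffices to show that $v=(\rho\kappa,0)+L_\xi U$ for some $\xi\in L^2$.

\emph{Step 2: reduction to scalars.} On each fibre, a trace free symmetric tensor is uniquely the sum of a TT tensor and the trace free part of $L_\xi\gamma$. By subtracting a Lie derivative along the fibres, we make the trace free part of $h|_\Sigma$ TT. Next write $h(\partial_s,\cdot)|_\Sigma$ as $d_\Sigma B$ plus a coclosed form, with $B$ of mean zero, and subtract $L_{B\partial_s}U$. Both vector fields are in $L^2$ with all their derivatives. The variation of $\tilde g$ now reads
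\[
\dot{\tilde g}=2\nu\,dx^2+2\,dx\,\alpha+Q(2\mu\gamma+\kappa),
\]
where $\alpha(x)$ is coclosed and $\kappa(x)$ is TT.

The form $\dot\omega$ is closed and $u^{-2}\dot\omega\in L^2$. Its restrictions to the fibres therefore tend to zero in $L^2(\Sigma)$ along a sequence $s\to\infty$. So $\dot\omega=d\dot\psi$, and we may linearize (\ref{ernst}).

Let $\mathrm{II}$ and $H$ be the second fundamental form and mean curvature of the fibres for $\tilde g$. The mixed component of $Ric_{\tilde g}$ is $\dv\mathring{\mathrm{II}}-\frac12d_\Sigma H$. The variation of $\mathring{\mathrm{II}}$ is $\frac12(Q\kappa_x-L_\alpha\gamma)$, and the variation of the right side of (\ref{ernst}) in this component is exact on each fibre. Hence $\dv_\gamma L_\alpha\gamma$ is exact. Pairing with $\alpha$ gives $L_\alpha\gamma=0$, and so $\alpha=0$.

The trace free tangential component of (\ref{ernst}) now gives
\[
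\mathring\nabla^2_\gamma\nu+\tfrac12(Q\kappa_x)_x=0 .
\]
The two terms are orthogonal in $L^2(\Sigma)$, so both vanish. Since $\Sigma$ has no conformal Killing fields, $\nu$ depends only on $x$. Since $\kappa\in L^2(dx)$, while a primitive of $1/Q$ is not in $L^2(dx)$, the tensor $\kappa$ is constant. We subtract $(\rho\kappa,0)$.

The remaining equations for $(\nu,\mu,\dot\cE)$ commute with averaging over $\Sigma$. We treat the part of mean zero and the mean separately.

\emph{Step 3: the part of mean zero.} Denote this part of $(\mu,\dot\cE)$ by $(\mu,\phi)$. We have $\phi/y\in L^2$; for the imaginary part this follows from the Poincar\'e inequality on $\Sigma$. Put
\[
Z=\frac{\cE_x}{y}=-\frac{2x(5+3x^2)}{(1-x^2)(1+3x^2)}+\frac{iq}{\rho}.
\]
A direct calculation and the second equation of (\ref{ernst}) give, respectively,
\begin{equation}\label{Z}
Q|Z|^2=x^2+3,\qquad Q^{-1}(QZ)_x=\tfrac12\big(Z^2-|Z|^2\big)+\frac2y .
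\end{equation}
The linearizations of the mixed Ricci equation and of the equation for $\cE$ are
\[
\mu_x=-\frac{\re(\bar Z\phi)}{2y},\qquad
\frac{(Q\phi_x)_x+\Delta_\gamma\phi}{Q}+2yZ\mu_x=2Z\phi_x-Z^2\re\phi .
\]
When we insert the first in the second, the terms containing $\bar\phi$ cancel:
\[
\frac{(Q\phi_x)_x+\Delta_\gamma\phi}{Q}-2Z\phi_x+\tfrac12\big(Z^2-|Z|^2\big)\phi=0 .
\]
Put $f=\phi\exp(-\int_0^xZ)$, so that $|f|=|\phi|/y\in L^2$. By (\ref{Z}),
\[
\rho\,\Delta_Gf=(Qf_x)_x+\Delta_\gamma f=\big(Q|Z|^2-2\rho\big)f=\tfrac12(5-x^2)f .
\]
The potential is positive and $G$ is complete, so $f=0$. Hence $\phi=0$ and $\mu_x=0$. The Gauss equation then shows that the curvature of the fibres is unchanged to first order. This means $\Delta_\gamma\mu=2\mu$, so $\mu=0$.

\emph{Step 4: the mean.} What is left of $v$ is a variation through warped products. Its component $b$ is a function of $x$ times $dA$. It has zero integral over $\Sigma$, so $b=0$. Write $\dot{\tilde g}=2\nu\,dx^2+\dot Q\gamma$, where $\nu$ and $\dot Q/Q$ lie in $L^2(dx)$. Let $\xi(x)$ be a primitive of $\nu$; it is bounded. Then
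\[
\rho_1=\dot\rho-\xi\rho_x,\qquad Q_1=\dot Q-\xi Q_x
\]
solve the linearization of (\ref{ode}) with $q$ fixed.

The first linearized equation has the solutions $x$ and $3x^2-1$. By choosing the additive constant in $\xi$, we get $\rho_1=a(3x^2-1)$ for a constant $a$. By the second equation, $Q_1-a(1-x^2)^2$ is affine in $x$. Since $Q_1/(1-x^2)\in L^2(dx)$, it follows that $Q_1=a(1-x^2)^2$. At $x=0$ the third equation reads
\[
-q^2Q_1=(12\rho^2-8\rho)\rho_1,\qquad\text{that is,}\qquad -\tfrac34a=\tfrac54a .
\]
So $a=0$, and the variation is $L_{\xi\partial_x}U$. Finally $\dot Q/Q=-4x\xi/(1-x^2)$ is in $L^2$. Hence so is $|\xi\partial_x|_G=|\xi|/u$.
\end{pf}

\subsection{The neck}

The \emph{neck} is the metric $G_0=ds^2+\cosh^2s\,d\tau^2+\gamma$.

\begin{lem}\label{neck}
(i) Let $G=ds^2+u^2d\tau^2+\gamma$ with $u''=u$. Decompose $h=f(ds^2-u^2d\tau^2)+h_1$ orthogonally at each point. Then on each fibre
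\[
\int_\Sigma|\nabla h|^2-2(\mathring Rh,h)\ \ge\ \int_\Sigma|\nabla_sh|^2+2|d_\Sigma f|^2+2\Big(4\frac{u'^2}{u^2}-2\Big)f^2 .
\]
(ii) On the neck, $\cP\ge0$ on $H^1$, and its null space is spanned by
\[
h_0=\cosh^{-2}s\,(ds^2-\cosh^2s\,d\tau^2).
\]
\end{lem}

\begin{pf}
The metric is a product of two surfaces of curvature $-1$. The symmetric tensors split into four parallel subbundles: trace free tensors on the first factor, trace free tensors on the second, mixed tensors, and combinations of the two metrics. The operator $\mathring R$ acts on them by $1,1,0,-1$.

The first component is $f(ds^2-u^2d\tau^2)$. Its derivative in the unit $\tau$ direction has squared norm $8(u'/u)^2f^2$. For the second component we use the identity
\[
\int_\Sigma|\nabla\kappa|^2=2\int_\Sigma|\dv\kappa|^2+2\int_\Sigma|\kappa|^2,
\]
valid for trace free $\kappa$. This proves (i), with equality when $h_1=0$.

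For $u=\cosh s$, integration by parts in $s$ turns (i) into
\[
\cP(h,h)\ge\|\nabla_sh_1\|^2+2\|d_\Sigma f\|^2+2\|f'+2f\tanh s\|^2,
\]
again with equality when $h_1=0$. A tensor in $L^2$ with $\nabla_sh_1=0$ vanishes. This proves (ii).
\end{pf}

\section{Approximate solutions}

We now work in the setting of Theorem \ref{t2}. The integer $k$ is large and
\[
\ep=k^{-2}.
\]
Constants $C,c>0$, and those implied by $O(\cdot)$ and $\asymp$, are independent of $k$ and of the parameter $p$ introduced below.

\subsection{Weil--Petersson geometry}

Let $\cT$ be the Teichm\"uller space of $\Sigma$. We use three known facts.
\begin{enumerate}
\item[(a)] The space $\cT$ is contractible, and its tangent space at $\gamma$ is the space of TT tensors. The universal curve over $\cT$ has a smooth connection, invariant under mapping classes. If the fibres over a path $\sigma(s)$ are identified by parallel transport, their hyperbolic metrics satisfy $\gamma_s'=\sigma'(s)$. See \cite{Tr}.
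\item[(b)] The Weil--Petersson metric, normalized by $|\kappa|^2=|\Sigma|^{-1}\int_\Sigma|\kappa|_\gamma^2\,dA$, has negative curvature. Any two points are joined by a unique geodesic, which minimizes length \cite{Tr,W}. So $d(\sigma,\Psi\sigma)$ is convex along geodesics.
\item[(c)] A pseudo-Anosov map has a unique invariant complete geodesic in $\cT$, its axis \cite{DW}. The function $d(\sigma,\Psi\sigma)$ attains its minimum $\ell>0$ exactly on the axis.
\end{enumerate}

Let $\cC\to\cT/\langle\Psi\rangle$ be the quotient of the universal curve. Its pullback by any loop generating the fundamental group of the base is $N$, and the resulting map $N\to\cC$ is a homotopy equivalence. So the Euler class $\mathsf e$ is a class on $\cC$.

Choose $T$ with $T\mathsf e[\Sigma]=q|\Sigma|$. We fix a closed form $\Omega_\cC$ in the class $T\mathsf e$ whose restriction to each fibre is $q\,dA$. To obtain it, take any representative. On each fibre, $q\,dA$ minus this representative has a unique coexact primitive. Extend these primitives to a 1-form on $\cC$ and add its differential.

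Consider sequences $\sigma=(\sigma_j)_{j\in\mathbb Z}$ in $\cT$ with $\sigma_{j+k}=\Psi\sigma_j$, taken modulo the simultaneous action of $\Psi$. Put
\[
d_j=d(\sigma_j,\sigma_{j+1}),\qquad E(\sigma)=\sum_{j=1}^k\big((kd_j/\ell)^4-1\big).
\]
Our parameter set is
\[
\cD_k=\big\{p=(\sigma,z):\ E(\sigma)\le\tfrac12,\ z\in\mathbb R^k,\ |z|\le\tfrac18\big\},
\]
and we extend $z_j$ periodically. Everything below also makes sense in a neighbourhood of $\cD_k$.

\begin{lem}\label{par}
We have $E\ge0$, with equality for equally spaced points on the axis. On $\cD_k$ we have $\frac12\le kd_j/\ell\le\frac32$. For large $k$, the segments $[\sigma_j,\sigma_{j+1}]$ project into a fixed compact subset of $\cT/\langle\Psi\rangle$. In particular $\cD_k$ is compact.
\end{lem}

\begin{pf}
Let $a_j=kd_j/\ell$. The triangle inequality gives $\sum(a_j-1)\ge0$. For $a\ge0$ we have $a^4-1\ge4(a-1)+3(a-1)^2$. Hence $E\ge0$. On $\cD_k$ we also get $|a_j-1|\le1/\sqrt6$ and $\sum d_j\le\ell(1+\frac1{8k})$.

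So $\Psi$ moves each point of the broken geodesic by at most $\ell(1+\frac1{8k})$. A small closed metric neighbourhood of the axis is compact modulo $\Psi$. On its boundary the displacement is at least $\ell+c$, and by convexity the same holds outside it.
\end{pf}

\subsection{The chain}

For $p\in\cD_k$ define
\begin{equation}\label{epj}
\ep_j=\frac{d_j^2+\ell^2\ep z_j}{24\pi}\asymp\ep,\qquad L_j=2\log\frac{2A}{\ep_j}=4\log k+O(1).
\end{equation}
Let $s_0=0$, $s_{j+1}=s_j+L_j$ and $c_j=\frac12(s_j+s_{j+1})$. The points $s_j$ will be the centres of the cells and the $c_j$ the centres of the necks. Set
\[
w=(u,1-\rho)=\sum_{j\in\mathbb Z}w_j,\qquad w_j(s)=w_*(s-s_j).
\]
By (\ref{asy}), we have $c\ep\le u\le C$ and
\begin{equation}\label{cosh}
u=\ep_j\cosh(s-c_j)\,\big(1+O(u)\big),\qquad \rho=1+O(u)\qquad\text{on }[s_j,s_{j+1}].
\end{equation}
On $J_j=[c_{j-1},c_j]$ we have $u\asymp e^{-|s-s_j|}$, and $\tilde w=w-w_j$ satisfies
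\begin{equation}\label{tail}
\tilde w=\tfrac12\big(1,\tfrac32\big)\big(\ep_je^{s-c_j}+\ep_{j-1}e^{c_{j-1}-s}\big)+O(\ep^4/u^2)=O(\ep^2/u).
\end{equation}
These estimates may be differentiated in $s$.

Fix a smooth even function $\chi$ that equals $1$ on $[-1,1]$, is supported in $[-2,2]$, and is nonincreasing on $[0,\infty)$. For $s\in[s_j,s_{j+1}]$, let $\sigma(s)$ be the point of the segment $[\sigma_j,\sigma_{j+1}]$ at distance $t(s)$ from $\sigma_j$, where $t(s_j)=0$ and
\begin{equation}\label{speed}
t'(s)=\frac{d_j}{I_j}\cdot\frac{1-\chi(\frac{s-s_j}2)-\chi(\frac{s-s_{j+1}}2)}{\cosh(s-c_j)} .
\end{equation}
The constant $I_j=\pi+O(\ep)$ is chosen so that $t(s_{j+1})=d_j$. Then $\sigma(s)=\sigma_j$ for $|s-s_j|\le2$, and $t'$ and its derivatives are $O(\ep^{3/2}/u)$.

The path $\sigma(s)$ projects to a smooth loop. We pull back $\cC$ by this loop and obtain a copy of $N$. Using the connection, we define on it
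\[
G_p=ds^2+\rho\gamma_s+u^2d\tau^2,\qquad \Omega_p=\text{the pullback of }\Omega_\cC,\qquad U_p=(G_p,\Omega_p).
\]
Then $[\Omega_p]=T\mathsf e$. We have $\Omega_p=q\,dA+\Xi$, where $\Xi$ is the product of $t'ds$ with a bounded 1-form. The pairs $U_p$ satisfy the hypotheses of (\ref{ell}) uniformly.

We will also differentiate in $p$. A tangent vector $\dot p$ is described by $(\dot\sigma_j,\dot L_j)_{j=1}^k$. We write $|\dot p|$ and $|\dot p|_\infty$ for its $\ell^2$ and $\ell^\infty$ norms. Along a path of parameters we identify the base circles by stretching each interval $|s-c_j|\le1$ with a fixed smooth profile, and by translations elsewhere. We identify the fibres by parallel transport. Then $\dot\Omega$ is exact, and on $[s_j,s_{j+1}]$
\begin{equation}\label{dotG}
|\nabla^i\dot G|+|\nabla^i\dot\Omega|\le C_i\big(|\dot\sigma_j|+|\dot\sigma_{j+1}|+|\dot L_j|+\ep^2|\dot p|_\infty\big).
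\end{equation}
The last term comes from the summands $w_n$ with $n\ne j,j+1$. In particular $\|\dot G\|_{H^1}\le C|\dot p|$.

We call $\dot p$ a \emph{stretching} if $\dot\sigma_j=0$ and $|\dot L_j|\le1$ for all $j$. Under a stretching, $s-s_n$ changes on $J_j$ at a rate $O(1+|n-j|)$, while $w_n$ decays geometrically in $|n-j|$. So the error bounds in (\ref{cosh}) and (\ref{tail}), and the bounds for $I_j-\pi$ and $t'$, also hold for the derivatives along a stretching.

\subsection{The error and the action}

\begin{lem}\label{err}
The functional $\cS'(U_p)$ is represented by a pair $\Theta_p$ with
\[
|\nabla^i\Theta_p|\le C_i\big(\ep^2/u+\ep^{3/2}\big),\qquad \|\Theta_p\|_*\le C\ep^{5/4}.
\]
The derivative of $\Theta_p$ along a stretching satisfies the same bounds.
\end{lem}

\begin{pf}
First ignore $\Xi$ and the dependence of $\gamma$ on $s$. Each $\mathsf L_i(w)$ is the sum of a linear function of $w''-w$ and a smooth function of $(w,w',w'')$ vanishing to second order at the origin. Also $\mathsf L_i(w_j)=0$. By (\ref{tail}), on $J_j$,
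\[
\mathsf L_i(w)=O(\ep^4/u^2)+O(u\cdot\ep^2/u)=O(\ep^2).
\]
So the eigenvalues (\ref{eig}) are $O(\ep^2/u)$.

Put $\theta=\dv\partial_s=(u\rho)'/(u\rho)$. Since $\gamma'$ is TT, the dependence of $\gamma$ on $s$ adds to $Ric_G$ the tensor
\[
-\tfrac14|\gamma'|_\gamma^2\,ds^2-\tfrac\rho2\big(\gamma''+\theta\gamma'-\gamma'\gamma^{-1}\gamma'\big)=O\big(t'^2+|t''+\theta t'|\big).
\]
We have $t'^2=O(\ep^3/u^2)=O(\ep^2/u)$. By (\ref{cosh}), $\theta=\tanh(s-c_j)+O(u)$. The cutoffs in (\ref{speed}) vary only where $u\asymp1$. Hence $t''+\theta t'=O(\ep^{3/2})$.

Finally $u\Xi=O(\ep^{3/2})$, so $\Xi$ contributes $O(\ep^{3/2})$ to the first component of $\Theta_p$. The form $u^3*(q\,dA)$ is closed and so annihilates exact 2-forms. We may therefore take $u\Xi$ as the second component.

The same reasoning applies to covariant derivatives and to derivatives along a stretching. The bound for the norm follows from
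\[
\int_{J_j}\big(\ep^4u^{-2}+\ep^3\big)u\,ds\le C\ep^3,\qquad k\ep^3=\ep^{5/2}.
\]
\end{pf}

\begin{lem}\label{act}
Let $S_*=\int_{\mathbb R}\cL(w_*)\,ds$. Then
\[
\frac{\cS(U_p)}{|\Sigma|}=kS_*+\sum_{j=1}^k\Big(3\ep_j^2-\frac{\ep_jd_j^2}{4\pi}\Big)+O(\ep^{5/2}\log k).
\]
The derivative of the error term along a stretching satisfies the same bound.
\end{lem}

\begin{pf}
Since $\gamma'$ is trace free and $\Xi$ is orthogonal to $dA$,
\[
\cS(U_p)=|\Sigma|\int_{s_0}^{s_k}\Big(\cL(w)-\tfrac14u\rho\,t'^2\Big)ds+\tfrac12\|u\Xi\|^2 .
\]
The last term is $O(k\ep^3)$. By (\ref{cosh}) and (\ref{speed}),
\[
\int_{s_j}^{s_{j+1}}u\rho\,t'^2\,ds=\frac{\ep_jd_j^2}{\pi}\big(1+O(\ep L_j)\big).
\]

On $J_j$ we expand $\cL$ about the solution $w_j$. The second derivatives of $\cL_3$ are $O(u)$, and $\int_{J_j}u(\ep^2/u)^2ds=O(\ep^3)$. Thus
\[
\int_{J_j}\cL(w)=\int_{J_j}\cL(w_j)+\Big[\cL_{w'}(w_j)\cdot\tilde w\Big]_{c_{j-1}}^{c_j}+\int_{J_j}\cL_2(\tilde w)+O(\ep^3).
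\]
Put $D_j=\ep_{j-1}^2+\ep_j^2$. By (\ref{asy}) and (\ref{tail}), the three terms on the right equal
\[
S_*+\tfrac34D_j,\qquad \tfrac32D_j,\qquad -\tfrac34D_j,
\]
each up to $O(\ep^3)$. Summing over $j$ gives the formula. All error terms were estimated by bounds that persist under differentiation along a stretching. This gives the last assertion.
\end{pf}

\section{A priori estimates}

Let $\cK_p$ be the space of tensors
\begin{equation}\label{zeta}
\zeta=\sum_{j=1}^k\big(\chi(s-s_j)\rho\kappa_j+l_jY_j\big),\qquad \kappa_j\in T_{\sigma_j}\cT,\quad l_j\in\mathbb R,
\end{equation}
where
\[
Y_j=\ep\Big(\frac{\chi(s-c_j)}{u\rho}\,ds^2+\frac{\chi'(s-c_j)}{u'\rho}\,u^2d\tau^2\Big).
\]
On the support of $\chi'(s-c_j)$ we have $|u'|\asymp\ep$. So $Y_j$ is bounded with all derivatives, and
\begin{equation}\label{znorm}
\|\zeta\|^2\asymp\|\zeta\|^2_{H^1}\asymp\sum_j\big(|\kappa_j|^2+\ep\,l_j^2\big).
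\end{equation}

Every $\zeta\in\cK_p$ is divergence free for $G_p$. For the first summands this holds because $\gamma_s$ is constant on their supports and $\kappa_j$ is TT. For $Y_j$ it follows from
\[
\dv\big(f_1\,ds^2+f_2\,u^2d\tau^2\big)=\Big(\frac{(u\rho f_1)'}{u\rho}-\frac{u'}{u}f_2\Big)ds,\qquad f_i=f_i(s).
\]

\begin{thm}\label{lin}
Let $k$ be large and $p\in\cD_k$. For every $\Theta$ with $\|\Theta\|_*<\infty$ there is a unique pair, consisting of a variation $v=(h,b)$ with $h\perp\cK_p$ and a tensor $\zeta\in\cK_p$, such that
\begin{equation}\label{lineq}
\cH(v,v')=\Theta(v')+\langle\zeta,h'\rangle\qquad\text{for all variations }v'.
\end{equation}
Moreover $\|v\|_2+\|\zeta\|\le C\|\Theta\|_*$.
\end{thm}

\begin{pf}
We first estimate a given solution with $\|v\|_0<\infty$. Let $R\ge2$. For each of the $2k$ centres $a\in\{s_j,c_j\}$ put
\[
W_a=\{|s-a|\le R\},\qquad W_a^+=\{|s-a|\le\tfrac12\log k\},\qquad W=\bigcup_aW_a .
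\]
The sets $W_a^+$ are disjoint.

\emph{Step 1.} We claim that for a fixed large $R$ and all large $k$,
\begin{equation}\label{step1}
\|v\|_0\le C\big(\|\Theta\|_{L^2}+\|\zeta\|+\|h\|_{L^2(W)}\big).
\end{equation}
Outside $W$, the functions $u$, $\rho-1$, $t'$ and $|u'/u|-1$ are $O(e^{-R}+k^{-1})$, together with their derivatives. So along each fibre outside $W$, the metric, connection and curvature are close to those of the product with $u=e^{\pm s}$. Given $\delta>0$, Lemma \ref{neck}(i) yields, for $R$ and $k$ large,
\[
\cP(h,h)\ge\|\nabla_sh\|^2-\delta\|h\|_{H^1}^2-C\|h\|^2_{L^2(W)} .
\]
Recall that $\theta=\dv\partial_s$. Expanding $\|\nabla_sh+\frac12\theta h\|^2\ge0$ gives
\[
\|\nabla_sh\|^2\ge\int\big(\tfrac12\theta'+\tfrac14\theta^2\big)|h|^2\ge\tfrac18\|h\|^2-C\|h\|^2_{L^2(W)} .
\]
We also have $\cP(h,h)\ge\|\nabla h\|^2-C\|h\|^2$. For small $\delta$, a convex combination of these estimates gives
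\[
\cP(h,h)\ge c\|h\|_{H^1}^2-C\|h\|_{L^2(W)}^2,
\]
with $c$ independent of $R$. Now take $v'=(-\bar h,b)$ in (\ref{lineq}). By (\ref{hess}), the left side is $\frac12\cP(h,h)+\|ub\|^2+\int\mathcal R$. The coefficients in (\ref{rem}) are bounded on $W$ and as small as we wish outside $W$. This proves (\ref{step1}). We fix $R$ from now on.

\emph{Step 2.} We claim that for every $\delta>0$ there is $C_\delta$ such that, for all large $k$ and all centres $a$,
\begin{equation}\label{step2}
\|h\|_{L^2(W_a)}+\|\zeta\|_{L^2(W_a)}\le\delta\|v\|_{0,W_a^+}+C_\delta\|\Theta\|_{L^2(W_a^+)} .
\end{equation}
Suppose this fails for some $\delta$. Translate $a$ to $0$ and divide the measure by $u(a)$. We obtain a sequence with $k\to\infty$ for which the left side equals $1$, while $\|v\|_{0,W_a^+}\le1/\delta$ and $\|\Theta\|_{L^2(W_a^+)}\to0$.

By Lemma \ref{par} we may assume that the fibre metrics converge. We may also assume that $v$ converges weakly on compact sets, that $h$ converges strongly in $L^2_{loc}$, and that $\zeta$ converges. The limit has $\|v\|_0<\infty$ and $(h,\zeta)\ne0$. There are two cases.

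If $a=s_j$, the limit lives on the cell, and $\zeta=\chi\rho\kappa_0$ for a TT tensor $\kappa_0$. The form $b$ is closed with zero integral over $\Sigma$, because it is a limit of exact forms. Test variations on the cell transplant to variations on $N$, so $\cH(v,v')=\langle\zeta,h'\rangle$ for all of them. By density we may take $v'=(\rho\kappa_0,0)$, and (\ref{kap}) gives $\kappa_0=0$. Proposition \ref{cell} then gives $h=\rho\kappa$. Since $h\perp\chi\rho\kappa$, we get $h=0$, a contradiction.

If $a=c_j$, then $G_p$ converges to the neck after rescaling $\tau$, and $u\Omega\to0$. The limit of $\zeta$ is $lY$ for some $l\in\mathbb R$, where
\[
Y=\frac{\chi}{\cosh s}\,ds^2+\frac{\chi'}{\sinh s}\cosh^2s\,d\tau^2,\qquad
\langle Y,h_0\rangle=|\Sigma|\int\frac{\chi-\chi'\coth s}{\cosh^2s}\,ds>0 .
\]
By (\ref{hess}) and (\ref{rem}), $-\frac12\cP(h,\bar h')=l\langle Y,h'\rangle$ for all $h'\in H^1$. Taking $h'=h_0=\bar h_0$ gives $l=0$. By Lemma \ref{neck}(ii), $h$ is then a multiple of $h_0$. Since $h\perp Y$, we get $h=0$, again a contradiction. This proves (\ref{step2}).

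\emph{Step 3.} Square (\ref{step2}), sum over $a$, and insert the result in (\ref{step1}) with $\delta$ small. This gives $\|v\|_0+\|\zeta\|\le C\|\Theta\|_{L^2}$. The stated estimate, and uniqueness, follow from (\ref{ell}) and (\ref{znorm}).

For fixed $k$, the variations with $\|v\|_0<\infty$ form a Hilbert space. On it, the form $\cH(v,(-\bar h',b'))$ is the sum of a coercive form and a compact one. Problem (\ref{lineq}) adds $\dim\cK_p$ unknowns and the same number of conditions. So it is Fredholm of index zero, and uniqueness implies existence.
\end{pf}

\section{Closed stationary vacuum spacetimes}

\subsection{Reduction to finite dimensions}

Write $\cS_p=\cS_{U_p}$.

\begin{prop}\label{nonlin}
For large $k$ and $p\in\cD_k$ there is a unique pair $(v_p,\zeta_p)$ with $\|v_p\|_2\le\ep$, $h_p\perp\cK_p$ and $\zeta_p\in\cK_p$ such that
\begin{equation}\label{nleq}
\cS_p'(v_p)v'=\langle\zeta_p,h'\rangle\qquad\text{for all variations }v'.
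\end{equation}
It depends smoothly on $p$, and
\begin{equation}\label{size}
\|v_p\|_2+\|\zeta_p\|\le C\ep^{5/4},\qquad \|h_p\|_{C^1}\le C\ep^{3/4}.
\end{equation}
\end{prop}

\begin{pf}
Since $u\ge c\ep$, the unweighted $H^3\times H^2$ norm of $(h,ub)$ on a unit ball of $N$ is at most $C\ep^{-1/2}\|v\|_2$. As $\dim N=3$, this also bounds $\|h\|_{C^1}+\|ub\|_{C^0}$.

Write $\cS_p'(v)=\Theta_p+\cH(v,\cdot)+\mathcal N(v)$. The first component of $\mathcal N$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and terms quadratic in $(h,ub)$. The second component is quadratic in $(h,ub)$. The coefficients are smooth functions of $h$ with uniform bounds. Sobolev multiplication on unit balls gives
\[
\|\mathcal N(v)-\mathcal N(v')\|_*\le C\ep^{-1/2}\big(\|v\|_2+\|v'\|_2\big)\|v-v'\|_2
\]
when $\|v\|_2,\|v'\|_2\le\ep$. Theorem \ref{lin}, Lemma \ref{err} and the contraction principle give existence, uniqueness and (\ref{size}). The linearization at the solution is invertible, so the implicit function theorem gives smooth dependence on $p$.
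\end{pf}

Define
\[
F(p)=\cS_p(v_p).
\]
In the next two proofs we drop the subscript $p$ from $v,h,\zeta$ and $G$. Along a path of parameters, extend $\zeta$ to a family in the spaces $\cK_p$ by keeping the $l_j$ fixed and the $\kappa_j$ parallel. The derivative of this family has norm at most $C|\dot p|_\infty\|\zeta\|$. Differentiating the condition $h\perp\cK_p$ gives
\begin{equation}\label{orth}
|\langle\zeta,\dot h\rangle|\le C|\dot p|_\infty\|\zeta\|\,\|h\| .
\end{equation}

\begin{prop}\label{crit}
If $k$ is large and $p\in\cD_k$ is a critical point of $F$, then $U=U_p+v_p$ is a smooth solution of (\ref{red}).
\end{prop}

\begin{pf}
Equation (\ref{nleq}) says that
\begin{equation}\label{first}
\cS'(U)v'=\langle\zeta,h'\rangle+\langle\beta h,\beta h'\rangle .
\end{equation}
By diffeomorphism invariance, the left side vanishes for $v'=L_\xi U$. By approximation we may take $\xi=\beta h\in H^2$. We have $\langle\zeta,L_\xi G\rangle=0$, because $\dv\zeta=0$. By Lemma \ref{err}, the inequality (\ref{ricneg}) holds for $G$ up to an error $O(\ep)|\xi|^2$. So (\ref{ghost}) and an integration by parts give
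\[
\tfrac12\|\xi\|_{H^1}^2\le\langle\xi,\beta L_\xi G\rangle
=-\langle\zeta,L_\xi h\rangle-\langle\xi,\beta L_\xi h\rangle
\le C\|h\|_{C^1}\|\xi\|_{H^1}\big(\|\zeta\|+\|\xi\|_{H^1}\big).
\]
By (\ref{size}),
\begin{equation}\label{beta}
\|\beta h\|\le C\ep^{3/4}\|\zeta\| .
\end{equation}

Write $\zeta$ as in (\ref{zeta}), and choose the tangent vector $\dot\sigma_j=\kappa_j$, $\dot L_j=l_j$. By (\ref{znorm}), $|\dot p|\le C\ep^{-1/2}\|\zeta\|$. We differentiate $F=\cS(U)-\frac12\|\beta h\|^2$ and use (\ref{first}):
\[
0=\dot F=\langle\zeta,\dot G\rangle+\langle\zeta,\dot h\rangle+\langle\beta h,\beta\dot G\rangle+O\big(|\dot p|\,\|\beta h\|\,\|h\|_{H^1}\big).
\]
From (\ref{dotG}), (\ref{size}), (\ref{orth}) and (\ref{beta}) we obtain
\begin{equation}\label{up}
\langle\zeta,\dot G\rangle\le C\ep^{1/4}\|\zeta\|^2 .
\end{equation}

We now bound the same quantity from below. For $|s-s_j|\le2$ we have $\dot G=\rho\kappa_j+\dot\rho\gamma+2u\dot u\,d\tau^2$. Hence
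\[
\langle\chi(s-s_j)\rho\kappa_j,\dot G\rangle\ge c|\kappa_j|^2 .
\]
Near $c_j$, the function $\dot G(\partial_s,\partial_s)$ is supported in $|s-c_j|\le1$ and has integral $2l_j$ in $s$. Hence
\[
\langle Y_j,\dot G\rangle=2\ep|\Sigma|\Big(l_j+\int\chi'(s-c_j)\frac{\dot u}{u'}\,ds\Big).
\]
On the support of $\chi'(s-c_j)$, the distance to the nearer of $s_j,s_{j+1}$ is fixed, and the distance to the other changes at the rate $l_j$. So there
\[
\dot u=-a_j(s)\,l_j+O(\ep^3|l|)\qquad\text{with } a_j>0 .
\]
Also $\chi'/u'\le0$. It follows that $l_j\langle Y_j,\dot G\rangle\ge2\ep|\Sigma|\big(l_j^2-C\ep^2|l|^2\big)$. Since $k\ep^2\to0$, summation and (\ref{znorm}) give $\langle\zeta,\dot G\rangle\ge c\|\zeta\|^2$.

Comparing with (\ref{up}), we find $\zeta=0$. Then $\beta h=0$ by (\ref{beta}), and $\cS'(U)=0$ by (\ref{first}). Finally, $\cS_p'(v)=0$ is a second order quasilinear elliptic system for $h\in H^3$, coupled to a first order elliptic system for $b\in H^2$. Bootstrapping shows that $v$ is smooth.
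\end{pf}

\begin{prop}\label{exp}
On $\cD_k$ we have
\[
F=F_k-\frac{\ell^4|\Sigma|}{192\pi^2}\,\ep^2\big(E(\sigma)-|z|^2+r(\sigma,z)\big),
\]
where $F_k$ is a constant and $|r|+|\nabla_zr|\le Ck^{-1}\log k$.
\end{prop}

\begin{pf}
By Taylor's formula,
\[
F(p)=\cS(U_p)+\Theta_p(v)+\int\mathcal B,\qquad |\mathcal B|\le C\big(|h|+|\nabla h|+|\nabla^2h|+|ub|\big)^2 .
\]
By Lemma \ref{err} and (\ref{size}), the last two terms are $O(\ep^{5/2})$.

Now differentiate along a stretching. With $v$ held fixed, $\dot\Theta_p$ and $\dot{\mathcal B}$ satisfy the same bounds as $\Theta_p$ and $\mathcal B$, by Lemma \ref{err} and (\ref{dotG}). The change of $v$ contributes $\langle\zeta,\dot h\rangle$, which is $O(\ep^{5/2})$ by (\ref{orth}). So Lemma \ref{act} holds with $F$ in place of $\cS(U_p)$.

By (\ref{epj}),
\[
3\ep_j^2-\frac{\ep_jd_j^2}{4\pi}=\frac{\ell^4\ep^2}{192\pi^2}\big(z_j^2-(kd_j/\ell)^4\big).
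\]
A unit vector $\dot z$, with $\sigma$ fixed, is a bounded multiple of a stretching. Since $\ep^{1/2}=k^{-1}$, the proposition follows.
\end{pf}

\subsection{Proofs of the theorems}

\noindent\emph{Proof of Theorem \ref{t2}.}
We show that $\tilde F=E-|z|^2+r$ has a critical point in $\cD_k$ when $k$ is large. Suppose it has none. Let $\sigma^0$ consist of equally spaced points on the axis, and let $D=\{z\in\mathbb R^k:|z|\le\frac18\}$. Follow the flow of $-\nabla\tilde F$, for a product metric in $(\sigma,z)$, from the points of $\{\sigma^0\}\times D$.

At the starting points $\tilde F\le o(1)$, and $\tilde F$ decreases along the flow. So $E\le\frac1{64}+o(1)$ as long as a trajectory stays in $\cD_k$. In particular it cannot reach $E=\frac12$. Since $\cD_k$ is compact and contains no critical point, each trajectory reaches $|z|=\frac18$ in finite time. There the derivative of $|z|^2$ along the flow is
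\[
4|z|^2-2z\cdot\nabla_zr>0 .
\]
Hence the $z$ coordinate of the first such point depends continuously on the starting point. This defines a retraction of $D$ onto $\partial D$, which is impossible.

So $F$ has a critical point $p\in\cD_k$. By Proposition \ref{crit}, we obtain a smooth solution of (\ref{red}) on $N$ with $\lambda=-1$ and $[\Omega]=T\mathsf e$. By Section 2.1 it defines the required metric $g_k$ on $M$. Since $\int u_*\rho_*\,ds=1$ and $\|h_p\|_{C^0}\to0$,
\[
\mathrm{Vol}(M,g_k)=\big(1+o(1)\big)\,|T|\,|\Sigma|\,k .
\]
\hfill$\Box$\medskip

\noindent\emph{Proof of Theorem \ref{t1}.}
The condition on the Euler class is necessary by Proposition \ref{nec}. Conversely, suppose that $\mathsf e\ne0$ in $H^2(N;\mathbb R)$.

The classes represented by nowhere vanishing closed 1-forms make up a nonempty open cone in $H^1(N;\mathbb R)$. By Poincar\'e duality, this cone contains a primitive integral class whose cup product with $\mathsf e$ is nonzero. That class defines a fibration of $N$ over the circle with connected fibre $\Sigma$ \cite{Ti}, and $\mathsf e[\Sigma]\ne0$. Since $N$ is hyperbolic, $\Sigma$ has genus at least 2 and the monodromy is isotopic to a pseudo-Anosov map \cite{Th}.

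So Theorem \ref{t2} applies. The volumes of the metrics $g_k$ tend to infinity, so infinitely many of them are pairwise non-isometric. They are complete because they are stationary and $M$ is closed.
\hfill$\Box$\medskip

\noindent\emph{Proof of Corollary \ref{c1}.}
By \cite{Ag}, $N$ has an oriented finite cover $N'$ that fibres over the circle. Then $b_2(N')>0$, so $N'$ carries a circle bundle whose Euler class is not torsion. Moreover, a class that is not torsion on $N$ pulls back to one that is not torsion on $N'$. Both existence statements now follow from Theorem \ref{t1}. The converse is Proposition \ref{nec}.
\hfill$\Box$

\begin{thebibliography}{99}
\bibitem{Ag} I. Agol, The virtual Haken conjecture (with an appendix by I. Agol, D. Groves and J. Manning), Doc. Math. 18 (2013), 1045--1087.
\bibitem{A} M. T. Anderson, On stationary vacuum solutions to the Einstein equations, Ann. Henri Poincar\'e 1 (2000), 977--994.
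\bibitem{A2} M. T. Anderson, Dehn filling and Einstein metrics in higher dimensions, J. Differential Geom. 73 (2006), 219--261.
\bibitem{ACD} M. T. Anderson, P. T. Chru\'sciel and E. Delay, Non-trivial, static, geodesically complete, vacuum space-times with a negative cosmological constant, JHEP 10 (2002), 063.
\bibitem{B} A. L. Besse, Einstein Manifolds, Springer, 1987.
\bibitem{BM} A. Butscher and R. Mazzeo, CMC hypersurfaces condensing to geodesic segments and rays in Riemannian manifolds, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 11 (2012), 653--706.
\bibitem{CEJM} A. Chamblin, R. Emparan, C. V. Johnson and R. C. Myers, Large $N$ phases, gravitational instantons and the nuts and bolts of AdS holography, Phys. Rev. D 59 (1999), 064010.
\bibitem{C} B.-L. Chen, On stationary solutions to the vacuum Einstein field equations, arXiv:1606.00543.
\bibitem{CD} P. T. Chru\'sciel and E. Delay, Non-singular, vacuum, stationary space-times with a negative cosmological constant, Ann. Henri Poincar\'e 8 (2007), 219--239.
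\bibitem{CR} P. E. Conner and F. Raymond, Actions of compact Lie groups on aspherical manifolds, in: Topology of Manifolds, Markham, 1970, 227--264.
\bibitem{DW} G. Daskalopoulos and R. Wentworth, Classification of Weil--Petersson isometries, Amer. J. Math. 125 (2003), 941--975.
\bibitem{EP} A. Einstein and W. Pauli, On the non-existence of regular stationary solutions of relativistic field equations, Ann. of Math. 44 (1943), 131--137.
\bibitem{F} J. Fine, Constant scalar curvature K\"ahler metrics on fibred complex surfaces, J. Differential Geom. 68 (2004), 397--432.
\bibitem{FW} A. Floer and A. Weinstein, Nonspreading wave packets for the cubic Schr\"odinger equation with a bounded potential, J. Funct. Anal. 69 (1986), 397--408.
\bibitem{K} Y. Kamishima, Completeness of Lorentz manifolds of constant curvature admitting Killing vector fields, J. Differential Geom. 37 (1993), 569--601.
\bibitem{KR} R. Kulkarni and F. Raymond, 3-dimensional Lorentz space-forms and Seifert fiber spaces, J. Differential Geom. 21 (1985), 231--268.
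\bibitem{L} A. Lichnerowicz, Th\'eories relativistes de la gravitation et de l'\'electromagn\'etisme, Masson, 1955.
\bibitem{MMP} J. Maldacena, A. Milekhin and F. Popov, Traversable wormholes in four dimensions, arXiv:1807.04726.
\bibitem{MS} R. Mann and C. Stelea, Nuttier (A)dS black holes in higher dimensions, arXiv:hep-th/0312285.
\bibitem{RS1} A. Romero and M. S\'anchez, An integral inequality on compact Lorentz manifolds, and its applications, Bull. London Math. Soc. 28 (1996), 509--513.
\bibitem{RS2} A. Romero and M. S\'anchez, A Gauss--Bonnet--Chern type obstruction for Killing vector fields on Lorentzian manifolds, arXiv:2404.07284.
\bibitem{Te} S. A. Teukolsky, Perturbations of a rotating black hole I, Astrophys. J. 185 (1973), 635--647.
\bibitem{Th} W. P. Thurston, Hyperbolic structures on 3-manifolds, II: Surface groups and 3-manifolds which fiber over the circle, arXiv:math/9801045.
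\bibitem{Ti} D. Tischler, On fibering certain foliated manifolds over $S^1$, Topology 9 (1970), 153--154.
\bibitem{Tr} A. J. Tromba, Teichm\"uller Theory in Riemannian Geometry, Birkh\"auser, 1992.
\bibitem{W} S. A. Wolpert, Geodesic length functions and the Nielsen problem, J. Differential Geom. 25 (1987), 275--296.
\end{thebibliography}
\end{document}
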